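# The computational price of heavy tails and outliers, via clipped operator-valued U-statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cherapanamjeri, Hopkins, Kathuria, Raghavendra and Tripuraneni asked whether heavy tails force a tradeoff between running time and accuracy. At confidence $1-2^{-d}$, a covariance matrix can be estimated in exponential time with spectral error $d^{1/2}/\sqrt n$. The best polynomial-time bound was $d^{3/4}/\sqrt n$, assuming certifiably bounded eighth moments. We obtain $d^{2/3}\log n/\sqrt n$ assuming only fourth moments, even with $d$ adversarial outliers. The exponent $2/3$ is optimal, even without outliers, under the conjectured hardness of detecting a noisy planted sparse vector. Along the way we improve the polynomial-time approximation factor for the value of the $2\to4$ norm from $d^{1/8}$ to $d^{1/16+\eta}$.

## 1. The problem and the results

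Let $X\in\mathbb R^d$, $d\ge2$, have $\Sigma=\mathbb EXX^\top\succ0$, and assume

$$\mathbb E\langle X,u\rangle^4\le\kappa^2(u^\top\Sigma u)^2\qquad\text{for all }u.\tag{1}$$

Call $X$ *certifiable* if the difference of the two sides is a sum of squares in $u$. Covariance estimation with unknown mean reduces to this setting by taking differences of disjoint pairs.

We draw $n$ independent copies of $X$. An adversary inspects them and replaces at most $t$. We want to estimate $\Sigma$ with failure probability $e^{-t}$, where $t$ is an integer with $d\le t\le n$.

### Previous results

Errors here are in operator norm, relative to $\|\Sigma\|$, with $\kappa$ and logarithms suppressed.

* Without computational constraints the optimal error is $\sqrt{t/n}$ [MZ, AZ, OR].
* Without outliers, the efficient estimator of Minsker and Wei [MW1] has error $\sqrt{dt/n}$.
* Cherapanamjeri et al. [CHKRT] improved this to $d^{3/4}/\sqrt n$ at $t=d$, assuming a sum-of-squares certificate for the eighth moments. They gave evidence that their median-of-means framework cannot do better. They left open whether a computational tradeoff exists, and whether $d^{3/4}$ can be improved.
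* With $t=\varepsilon n$ and a large polynomial sample size, error $\sqrt\varepsilon$ is efficiently achievable for certifiable data [KSS]. With uncertified fourth moments, the best bound is $d^{1/4}\sqrt\varepsilon$, due to Hopkins and Tiegel [HT].
* For sub-Gaussian data, Diakonikolas, Hopkins, Pensia and Tiegel [DHPT] obtain constant relative error from $\varepsilon^2d^{2+\eta}+d^{1+\eta}$ samples. They give a nearly matching low-degree lower bound for contaminated data.

### New results

**Theorem 1.** Fix $\eta\in(0,1)$ and put

$$\alpha=C\kappa\log n\cdot\frac{(dt)^{1/3}+d^{1/8+\eta}\sqrt t}{\sqrt n},$$

where $C$ is an absolute constant. Suppose $\alpha\le1$. Given $\kappa$, $t$ and the corrupted sample, an algorithm running in time $n^{O(1/\eta)}$ returns $\hat\Sigma$ such that, with probability at least $1-e^{-t}$,

$$(1-\alpha)\Sigma\preceq\hat\Sigma\preceq(1+\alpha)\Sigma .$$

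For certifiable $X$, the factor $d^{1/8+\eta}$ can be replaced by $1$, and the algorithm uses only degree-four sum-of-squares programs.

Taking $t=d$ and $\eta=1/32$ gives error $O(\kappa d^{2/3}\log n/\sqrt n)$. For large samples with $\varepsilon n$ outliers, the theorem improves $d^{1/4}\sqrt\varepsilon$ to $d^{1/8+\eta}\sqrt\varepsilon$, up to the logarithm. We use the customary model of real arithmetic, with semidefinite programs solved to a prescribed additive accuracy.

For the lower bound, fix $p\in(0,1)$. Given a unit vector $u$ and $q\in(0,1)$, let $\nu_{u,q}$ be the law of

$$g_\perp+\frac{s+g}{\sqrt2}\,u .$$

Here $g_\perp\sim N(0,I-uu^\top)$, $g\sim N(0,1)$ and $s$ are independent. The variable $s$ equals each of $\pm p^{-1/2}$ with probability $q/2$, and is otherwise $0$.

**Planted vector hypothesis.** Fix $0<a\le1/3$ and $0<b<2-2a$. Let $p=d^{-a}$ and $m=\lfloor d^b\rfloor$. No randomized polynomial-time test distinguishes $N(0,I)^{\otimes m}$ from $\nu_{u,p}^{\otimes m}$, with $u$ uniform and hidden, with error probability tending to $0$.

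This is the threshold $m\approx p^2d^2$ predicted by Mao and Wein [MaW] for noisy planted vectors. Section 7 verifies the supporting low-degree bound for this exact model.

**Theorem 2.** Fix $1\le\gamma<2$, $\theta\ge2(1+\gamma)/3$ and $\eta\in(0,1)$. Let $t=\lceil d^\gamma\rceil$ and $n=\lceil d^\theta\rceil$. Under the hypothesis, no polynomial-time estimator achieves

$$\|\hat\Sigma-\Sigma\|\le d^{-\eta}\,\frac{(dt)^{1/3}}{\sqrt n}\,\|\Sigma\|$$

with probability $1-2^{-t}$ on *uncorrupted* samples from every centered certifiable distribution with $\kappa=6$.

Thus, under the hypothesis, the optimal polynomial-time rate at $t=d^\gamma$ is $(dt)^{1/3}/\sqrt n$, up to subpolynomial factors. This holds for $1\le\gamma<5/4$ under (1) alone, and for $1\le\gamma<2$ for certifiable distributions. For certifiable distributions and $t\ge d^2$, Theorem 1 attains the statistical optimum up to a logarithm. We do not determine the optimal rate for $t\ll d$, or for $t\gg d^{5/4}$ without certifiability.

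**Theorem 3.** For fixed $\eta>0$, the norm $\|R\|_{2\to4}=\max_{\|v\|_2=1}\|Rv\|_4$ of any real matrix with $d$ columns can be approximated within a factor $O(d^{1/16+\eta})$ in polynomial time.

The best previous factor is $d^{1/8}$ [HT]. That algorithm also finds a vector, whereas ours computes only the value.

**Corollary 4 (regression).** Suppose $(X,Y)\in\mathbb R^d\times\mathbb R$ satisfies (1). Let $\beta^*$ minimize $\mathbb E(Y-\langle\beta,X\rangle)^2$, with minimum $\sigma^2$. From $n\ge C_\kappa d^{4/3}\log^2d$ uncorrupted samples one can compute, in polynomial time, $\hat\beta$ with

$$\mathbb E_X\langle X,\hat\beta-\beta^*\rangle^2\le C\kappa^2\sigma^2d/n$$

with probability at least $1-2^{-d}$.

The result of [CHKRT] needs $n\gtrsim d^{3/2}$, isotropy and certifiable eighth moments. Smaller samples suffice when the covariance is known or well conditioned [Dep, ORT]. Corollary 4 assumes neither.

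### The method

Minsker and Wei [MW1] pass the kernel of an operator-valued U-statistic through a bounded influence function. The result concentrates in operator norm under four moments, and the pairs on which the function saturates are treated separately.

We build a *certificate* in which a similar clipping appears. To detect outliers, we must certify that no $t$ genuine points carry much variance in one direction. Squaring that quantity produces an operator-valued U-statistic. We remove the large eigenspaces of the fourth-moment operator, reverse the order of the two matrix factors, and clip the kernel. The clipped statistic concentrates. The part removed by clipping is a quadratic form controlled by the quantity being bounded.

Reordering tensor indices is a familiar device for random tensors [GM]. Section 3 is inspired by the Frobenius-norm comparison of pseudo-moments in [BKS]. The outer algorithm is the standard filter [DK], and handling heavy tails by deleting a few points follows [DKP].

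## 2. Preliminaries

We write $|\cdot|$ for the Euclidean (Frobenius) norm of a vector, matrix or tensor, and $\|\cdot\|$ for the operator norm. The letter $C$ denotes absolute constants, and $L=\log(2n^2d)$.

In Sections 2–5, $x\in\mathbb R^d$ satisfies

$$\mathbb E\langle x,u\rangle^4\le|u|^4\ \text{ for all }u,\qquad \mathbb E|x|^4\le r^2,\qquad r\ge1.\tag{2}$$

The vectors $x',x_i,x_i'$ are independent copies of $x$, and $\mathbb E'$ averages over $x'$. By (2) and Cauchy–Schwarz, for every scalar function $f$,

$$\mathbb E\langle x,x'\rangle^4\le r^2,\qquad \|\mathbb Ef(x)xx^\top\|\le(\mathbb Ef^2)^{1/2}.\tag{3}$$

For a matrix $R$ with rows $u_a$, Minkowski's inequality gives $(\mathbb E|Rx|^4)^{1/2}\le\sum_a|u_a|^2=|R|^2$. In particular, $r=d$ is always admissible. Contracting a tensor $U$ with one vector at a time gives

$$\mathbb E\langle U,x_1\otimes\dots\otimes x_k\rangle^4\le|U|^4.\tag{4}$$

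**Pseudo-expectations.** Fix an even $D\ge4$. Let $\mathcal P$ be the set of linear functionals $\tilde{\mathbb E}$ on polynomials of degree at most $D$ in $(w,v)\in\mathbb R^n\times\mathbb R^d$ such that $\tilde{\mathbb E}1=1$ and

$$\tilde{\mathbb E}[(w_i^2-w_i)f]=0,\quad \tilde{\mathbb E}f^2\ge0,\quad \tilde{\mathbb E}\Big[\Big(t-\sum_iw_i\Big)f^2\Big]\ge0,\quad \tilde{\mathbb E}[(1-|v|^2)f^2]\ge0,$$

whenever the degrees permit. Linear optimization over $\mathcal P$ is a semidefinite program of size $(n+d)^{O(D)}$. Evaluation at any point satisfying the constraints belongs to $\mathcal P$.

For vectors $f,g$ of polynomials of degree at most $D/2$, and a constant matrix $R$, positivity on squares gives

$$(\tilde{\mathbb E}\langle f,g\rangle)^2\le\tilde{\mathbb E}|f|^2\,\tilde{\mathbb E}|g|^2,\qquad \tilde{\mathbb E}f^\top Rf\le\|R\|\,\tilde{\mathbb E}|f|^2.$$

**Probability tools.** Besides symmetrization and the contraction principle, we use three standard inequalities.

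* *Matrix Khintchine* [Tro, Theorem 4.1.1]. For symmetric $k\times k$ matrices $Z_i$ and independent signs $\epsilon_i$,
$$\mathbb E\Big\|\sum\epsilon_iZ_i\Big\|\le\sqrt{2\log(2k)}\,\Big\|\sum Z_i^2\Big\|^{1/2}.$$
* *Control by two points* [Tal, Theorem 3.1.1]. For a product probability measure and a measurable set $\mathcal A$,
$$\mathbb P\Big(\min_{a,a'\in\mathcal A}\#\{i:x_i\notin\{a_i,a_i'\}\}\ge k\Big)\le2^{-k}\,\mathbb P(\mathcal A)^{-2}.$$
* *Talagrand–Bousquet* [Bou]. For a separable class of functions with $0\le f\le h$ and $\mathbb Ef^2\le1$, put $Z=\sup_f|\sum_{i\le n}(f(x_i)-\mathbb Ef)|$. With probability at least $1-e^{-y}$, we have $Z\le C(\mathbb EZ+\sqrt{ny}+hy)$.

**Lemma 5 (Rudelson's argument [Rud]).** Let $Z_i$ be at most $n$ independent, bounded, positive semidefinite operators on a separable Hilbert space, each of rank at most $nd$. Then

$$\mathbb E\Big\|\sum Z_i\Big\|\le2\Big\|\sum\mathbb EZ_i\Big\|+8L\,\mathbb E\max_i\|Z_i\|.$$

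*Proof.* Call the left side $\mu$, and put $b=\mathbb E\max\|Z_i\|$. Any realization of the $Z_i$ is supported on a subspace of dimension at most $n^2d$. Symmetrization, Khintchine and Cauchy–Schwarz give $\mu\le\|\sum\mathbb EZ_i\|+2\sqrt{2Lb\mu}$. The last term is at most $\mu/2+4Lb$. ∎

## 3. Certifying fourth moments

Let $T=T(v)=\mathbb E\langle x,v\rangle^4$. This section uses only the variables $v$.

**Proposition 6.** If $j\ge2$ is a power of two and $D=12j$, then every $\tilde{\mathbb E}\in\mathcal P$ satisfies $\tilde{\mathbb E}T\le r^{1/4+1/(2j)}$.

*Proof.* Write $f\le_{\rm s}g$ if $g-f=s_0+(1-|v|^2)s_1$ with $s_0,s_1$ sums of squares. Polynomials of this form are closed under sums and products. Define

$$z=\mathbb E\langle x,v\rangle^3x,\qquad M=\mathbb E\langle x,z\rangle^2xx^\top,\qquad m_k=\tilde{\mathbb E}T^{kj}.$$

We bound $\tilde{\mathbb E}\operatorname{tr}M^j$ from both sides.

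*Lower bound.* Since $\langle z,v\rangle=T$, Lagrange's identity gives $T^2\le_{\rm s}|z|^2$. Expanding the square shows that

$$v^\top Mv-T^3=\mathbb E\langle x,v\rangle^2\langle x,z-Tv\rangle^2+2T(|z|^2-T^2).$$

Hence $0\le_{\rm s}T^3\le_{\rm s}v^\top Mv$, in degree 12. Square repeatedly, using $(v^\top M^iv)^2\le_{\rm s}v^\top M^{2i}v$. In degree $12j$ this gives

$$T^{3j}\le_{\rm s}|M^{j/2}v|^2\le_{\rm s}\operatorname{tr}M^j.$$

Thus $m_3\le\tilde{\mathbb E}\operatorname{tr}M^j$.

*Upper bound.* With indices modulo $j$, we have $\operatorname{tr}M^j=\langle\Theta,z^{\otimes2j}\rangle$, where

$$\Theta=\mathbb E\prod_{a=1}^j\langle x_a,x_{a+1}\rangle\ \bigotimes_{a=1}^jx_a^{\otimes2}.$$

Put $\Phi=\mathbb E\langle x,x'\rangle^2(x\otimes x')(x\otimes x')^\top\succeq0$. Then

$$|\Theta|^2=\mathbb E\prod_a\langle x_a,x_a'\rangle^2\langle x_a,x_{a+1}\rangle\langle x_a',x_{a+1}'\rangle=\operatorname{tr}\Phi^j.$$

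Cauchy–Schwarz with (3) and (4) gives $\|\Phi\|\le r$. Likewise $\operatorname{tr}\Phi=\mathbb E\langle x,x'\rangle^2|x|^2|x'|^2\le r^3$. So $|\Theta|^2\le r^{j+2}$.

Let $\mathbf x=x_1\otimes\dots\otimes x_{2j}$ and $\mathbf v=v^{\otimes2j}$. Then $z^{\otimes2j}=\mathbb E\langle\mathbf x,\mathbf v\rangle^3\mathbf x$, and therefore

$$\tilde{\mathbb E}\operatorname{tr}M^j\le\big(\tilde{\mathbb E}\,\mathbb E\langle\mathbf x,\mathbf v\rangle^4\big)^{1/2}\big(\tilde{\mathbb E}\,\mathbb E\langle\Theta,\mathbf x\rangle^2\langle\mathbf x,\mathbf v\rangle^2\big)^{1/2}\le m_2^{1/2}|\Theta|.$$

The last step uses $\tilde{\mathbb E}|\mathbf v|^2\le1$ and $\|\mathbb E\langle\Theta,\mathbf x\rangle^2\mathbf x\mathbf x^\top\|\le|\Theta|^2$, which follows from (4).

*Conclusion.* Since $T^j$ is a square, Cauchy–Schwarz gives $m_1^2\le m_2$ and $m_2^2\le m_1m_3$. Thus $m_2^{3/2}\le m_3\le m_2^{1/2}|\Theta|$. Finally,

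$$(\tilde{\mathbb E}T)^{2j}\le m_2\le|\Theta|\le r^{(j+2)/2}.\qquad∎$$

**Proof of Theorem 3.** By homogeneity assume $\|R\|_{2\to4}=1$. If $R$ has $k$ rows, let $x$ be $k^{1/4}$ times a uniformly random row. Then (2) holds with $r=d$, and $T(v)=\|Rv\|_4^4$. The value $\max\tilde{\mathbb E}T$ lies between $1$ and $d^{1/4+1/(2j)}$. Take fourth roots and choose $j\ge1/(8\eta)$. ∎

From now on, $\Lambda\ge1$ is a known bound on $\sup_{\mathcal P}\tilde{\mathbb E}T$. Proposition 6 always supplies one. If $|v|^4-T$ is a sum of squares, we take $D=4$ and $\Lambda=1$.

## 4. The clipped U-statistic

The next lemma is a block-matrix version of the moment inequalities for matrix U-statistics in [MW2]. We include a proof.

**Lemma 7.** Let $H(x,x')=H(x',x)^\top$ take values in square matrices of size at most $d$. Suppose that

* $|\mathbb Ef(x)^\top H(x,x')g(x')|\le a\|f\|_{L^2}\|g\|_{L^2}$ for all vector-valued $f,g$;
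* $\|\mathbb E'H(x,x')H(x,x')^\top\|\le\sigma^2$ for all $x$;
* $\|H(x,x')\|\le b$ for all $x,x'$.

Then the block matrix $\mathbf H=(H(x_i,x_j)1_{i\ne j})_{i,j\le n}$ satisfies

$$\mathbb E\|\mathbf H\|\le C(na+\sqrt{nL}\,\sigma+Lb).$$

*Proof.* Choose $I\subseteq[n]$ uniformly and put $J=I^c$. The matrix $\mathbf H$ is four times the average of its $I\times J$ submatrix, padded with zeros. So it suffices to bound that submatrix for fixed $I$.

Let $R(x)=(H(x,x_j))_{j\in J}$ be a block row. Lemma 5, applied conditionally on $(x_j)_{j\in J}$, gives

$$\mathbb E\|\mathbf H_{IJ}\|^2\le2n\,\mathbb E\|\mathbb E_xR(x)^\top R(x)\|+8L\,\mathbb E\max_{i\in I}\|R(x_i)\|^2.$$

For the first term, let $Q_j$ map a vector $u$ to the function $H(\cdot,x_j)u\in L^2$. Then $\|\mathbb E_xR^\top R\|=\|\sum_jQ_jQ_j^*\|$. The first two assumptions give $\|\mathbb EQ_jQ_j^*\|\le a^2$ and $\|Q_j\|^2\le\sigma^2$. By Lemma 5, the expected norm is at most $2na^2+8L\sigma^2$.

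For the second term,

$$\max_{i\in I}\|R(x_i)\|^2=\Big\|\sum_{j\in J}\bigoplus_{i\in I}H(x_i,x_j)H(x_i,x_j)^\top\Big\|.$$

Lemma 5, now conditionally on $(x_i)_{i\in I}$, bounds its expectation by $2n\sigma^2+8Lb^2$. Combine the bounds and take square roots. ∎

Define

$$V(x_1,\dots,x_n)=\sup_{\tilde{\mathbb E}\in\mathcal P}\sum_i\tilde{\mathbb E}\,w_i\langle x_i,v\rangle^2,\qquad \Delta_0=L\sqrt n\,\big(\sqrt{\Lambda t}+(rt)^{1/3}\big).$$

Since $w_i=w_i^2$ and $1-w_i=(1-w_i)^2$ under $\tilde{\mathbb E}$, each summand lies between $0$ and $\tilde{\mathbb E}\langle x_i,v\rangle^2$.

**Proposition 8.** If $t\ge r$ and $|x|^2\le\sqrt{nt}$ almost surely, then $\mathbb EV\le C\Delta_0$.

*Proof.* Put $\lambda=\max\{1,r^{2/3}t^{-1/3}\}$.

**Step 1: split the fourth-moment operator.** Let $A=xx^\top$. On symmetric matrices consider the positive operator $M\mapsto\mathbb E\langle A,M\rangle A$. Its squared Hilbert–Schmidt norm is $\mathbb E\langle x,x'\rangle^4\le r^2$. Hence it has at most $r^2/\lambda^2$ eigenvalues $\mu_s>\lambda$. Let $M_s$ be corresponding orthonormal eigenvectors, and define the following functions of $x$:

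$$\xi_s=\mu_s^{-1/2}\langle A,M_s\rangle,\qquad F=\sum_s\sqrt{\mu_s}\,\xi_sM_s,\qquad N=A-F.$$

Thus $F$ and $N$ are the projections of $A$ onto complementary spectral subspaces. It follows that $\mathbb E\xi\xi^\top=I$ and $|N|\le|x|^2$, and that for all $u,u'$,

$$\sum_s\mu_s(u^\top M_su')^2+\mathbb E(u^\top Nu')^2=\mathbb E(u^\top Au')^2\le|u|^2|u'|^2.\tag{5}$$

Cauchy–Schwarz and (5) give $\|F\|\le|\xi|$. Also $\mathbb E\langle N,M\rangle^2\le\lambda|M|^2$ for every matrix $M$. By duality, for scalar $f$,

$$|\mathbb Ef(x)N|^2\le\lambda\,\mathbb Ef^2.\tag{6}$$

**Step 2: irregular points.** Let $\Omega=\{x:|x|^2\le\lambda\sqrt n,\ |\xi|^2\le n\}$. Markov's inequality gives $\mathbb P(\Omega^c)\le2r^2/(\lambda^2n)$. Points outside $\Omega$ contribute at most $\|\sum_{x_i\notin\Omega}A_i\|$ to $V$. By (3) and Lemma 5,

$$\mathbb E\Big\|\sum_{x_i\notin\Omega}A_i\Big\|\le C\sqrt n\,r/\lambda+8L\sqrt{nt}.\tag{7}$$

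For the rest of the proof, sums run over indices with $x_i\in\Omega$. Fix $\tilde{\mathbb E}\in\mathcal P$, put $y_i=w_i\langle x_i,v\rangle$, and write

$$q=\tilde{\mathbb E}\sum_iy_i^2=q_F+q_N,\qquad q_F=\tilde{\mathbb E}\sum_iw_iv^\top F_iv,\qquad q_N=\tilde{\mathbb E}\sum_iw_iv^\top N_iv.$$

**Step 3: large eigenvalues.** Let $\phi_s=\sqrt{\mu_s}\,v^\top M_sv$. By the identity in (5), $T-|\phi|^2$ is a sum of squares. With $\Xi=\sum_i\xi_i\xi_i^\top$,

$$q_F^2=\Big(\tilde{\mathbb E}\Big\langle\sum_iw_i\xi_i,\phi\Big\rangle\Big)^2\le t\,\|\Xi\|\,\Lambda.\tag{8}$$

Lemma 5 gives $\mathbb E\|\Xi\|\le CLn$.

**Step 4: reverse and clip.** By Cauchy–Schwarz,

$$q_N^2\le\tilde{\mathbb E}\Big|\sum_iw_iN_iv\Big|^2=\tilde{\mathbb E}\sum_iw_i^2|N_iv|^2+\tilde{\mathbb E}\sum_{i\ne j}(w_iv)^\top N_jN_i(w_jv).$$

The reversed order is legitimate because $v^\top N_iN_jv=v^\top N_jN_iv$.

On $\Omega$ we have $N^2\preceq2A^2+2F^2\preceq2\lambda\sqrt n\,A+2nI$. So the diagonal sum is at most $2\lambda\sqrt n\,q+2nt$.

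Let $\psi$ clip a real number to $[-\sqrt n,\sqrt n]$. For $x,x'\in\Omega$ define

$$K(x,x')=\langle x,x'\rangle-\psi(\langle x,x'\rangle),\qquad H(x,x')=N'N-K(x,x')\,x'x^\top,$$

where primes denote evaluation at $x'$. Set both kernels to zero outside $\Omega^2$. Both have the symmetry required in Lemma 7.

The off-diagonal sum equals

$$\tilde{\mathbb E}\sum_{i\ne j}(w_iv)^\top H(x_i,x_j)(w_jv)+\tilde{\mathbb E}\sum_{i\ne j}K(x_i,x_j)y_iy_j.$$

Since $\tilde{\mathbb E}\sum_i|w_iv|^2\le t$, we obtain

$$q_N^2\le\big(2\lambda\sqrt n+\|\mathbf K\|\big)\,q+2nt+t\|\mathbf H\|.\tag{9}$$

**Step 5: bound the two kernels.** For $x\in\Omega$ we have $\mathbb E'\langle x,x'\rangle^4\le\lambda^2n$. Also $|K|\le|\langle x,x'\rangle|\,1\{|\langle x,x'\rangle|>\sqrt n\}$. Hence

$$\mathbb E'|K|\le\lambda^2/\sqrt n,\qquad\mathbb E'K^2\le\lambda^2,\qquad|K|\le\lambda\sqrt n.$$

By the Schur test, the first bound is an admissible value of $a$ in Lemma 7. Therefore

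$$\mathbb E\|\mathbf K\|\le CL\lambda^2\sqrt n.\tag{10}$$

We now check the three assumptions for $H$.

*Bilinear form.* We may assume that $f$ and $g$ vanish outside $\Omega$. By independence, Cauchy–Schwarz and (6),

$$|\mathbb Ef(x)^\top N'Ng(x')|=\Big|\sum_{a,b,c}\mathbb E[f_aN_{bc}]\;\mathbb E[g_cN_{ab}]\Big|\le\lambda\|f\|_{L^2}\|g\|_{L^2}.$$

By (3), $\mathbb E'|K|\langle f(x),x'\rangle^2\le\lambda|f(x)|^2$, and symmetrically for $g$. Cauchy–Schwarz then gives

$$|\mathbb EK\langle f(x),x'\rangle\langle g(x'),x\rangle|\le\lambda\|f\|_{L^2}\|g\|_{L^2}.$$

So $a=2\lambda$ is admissible.

*Variance.* For a unit vector $u$ and $x\in\Omega$, apply (5) to each row of $N$ to get $\mathbb E'|NN'u|^2\le|N|^2$. Thus

$$\mathbb E'|H^\top u|^2\le2|N|^2+2|x|^2\,\mathbb E'\langle x,x'\rangle^2\langle x',u\rangle^2\le4|x|^4\le4\lambda^2n.$$

*Uniform bound.* We have $N'N=A'A-F'A-N'F$ and $A'A=\langle x,x'\rangle x'x^\top$. So on $\Omega^2$,

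$$H=\psi(\langle x,x'\rangle)\,x'x^\top-F'A-N'F.$$

Each term has norm at most $\lambda n$.

Lemma 7 now yields

$$\mathbb E\|\mathbf H\|\le CL\lambda n.\tag{11}$$

**Step 6: combine.** Since $q^2\le2q_F^2+2q_N^2$, inequalities (8) and (9) imply

$$q\le4\lambda\sqrt n+2\|\mathbf K\|+\big(2t\Lambda\|\Xi\|+4nt+2t\|\mathbf H\|\big)^{1/2}.$$

The right side does not depend on $\tilde{\mathbb E}$. Taking expectations and using (7), (10) and (11),

$$\mathbb EV\le CL\sqrt n\,\big(r/\lambda+\lambda^2+\sqrt{t\lambda}+\sqrt{t\Lambda}\big).$$

Because $t\ge r$, both $r/\lambda$ and $\lambda^2$ are at most $(rt)^{1/3}$. Also $\sqrt{t\lambda}\le\sqrt t+(rt)^{1/3}$. ∎

## 5. Exponentially high confidence

**Proposition 9.** Assume (2) and $\max\{2,r\}\le t\le n$. Put $\Delta=C_0\Delta_0$ for a large absolute constant $C_0$. With probability at least $1-e^{-t}$ there is $G\subseteq[n]$ with $\#G^c\le12t$ such that:

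* **(a)** $\sum_{i\in G}\tilde{\mathbb E}w_i\langle x_i,v\rangle^2\le\Delta$ for all $\tilde{\mathbb E}\in\mathcal P$;
* **(b)** $\|\sum_{i\in G}p_ix_ix_i^\top\|\le k\Delta$ whenever $k\ge1$, $p_i\in[0,1]$ and $\sum p_i\le kt$;
* **(c)** $\|\sum_{i\in G}x_ix_i^\top-n\,\mathbb Exx^\top\|\le\Delta$.

*Proof.* Let $\bar x=x\,1\{|x|^2\le\sqrt{nt}\}$. Then $\mathbb P(\bar x\ne x)\le r^2/(nt)\le t/n$. Truncation preserves (2). It also preserves $\Lambda$, because it subtracts a sum of squares from $T$.

(a) Let $\mathcal A$ be the set of samples $(a_i)$ with $V(\bar a_1,\dots,\bar a_n)\le C\Delta_0$ and $\#\{i:\bar a_i\ne a_i\}\le4t$. For suitable $C$, Proposition 8 and Markov's inequality give $\mathbb P(\mathcal A)\ge1/2$.

Apply control by two points. Except with probability $4\cdot2^{-4t}\le e^{-t}/2$, there are $a,a'\in\mathcal A$ with $x_i\in\{a_i,a_i'\}$ for all but $4t$ indices. Let $G$ consist of the matched indices for which $\bar x_i=x_i$. Then $\#G^c\le12t$. All summands in $V$ are nonnegative, so the sum in (a) is at most $V(\bar a)+V(\bar a')\le C\Delta_0$.

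(b) The vector $(p_i/k)$ is a convex combination of indicators of sets of size at most $t$. Applying (a) to point evaluations gives the bound $kC\Delta_0$.

(c) Put $h=L\sqrt{n/t}$, so that $ht=L\sqrt{nt}\le\Delta_0$. For unit $u$ and $s\in\{h,2h\}$, let $f_{s,u}(x)=\min\{\langle\bar x,u\rangle^2,s\}$. Let $Z$ be the supremum of $|\sum_i(f(x_i)-\mathbb Ef)|$ over these functions. Symmetrization, contraction, Khintchine, Lemma 5 and (3) give

$$\mathbb EZ\le C\,\mathbb E\Big\|\sum\epsilon_i\bar x_i\bar x_i^\top\Big\|\le C\Big(L\,\mathbb E\Big\|\sum|\bar x_i|^2\bar x_i\bar x_i^\top\Big\|\Big)^{1/2}\le C\sqrt{L(nr+Lnt)}\le Cht.$$

By Talagrand–Bousquet, $Z\le Cht$ except with probability $e^{-2t}\le e^{-t}/2$.

By (2), $0\le\mathbb E\langle x,u\rangle^2-\mathbb Ef_{s,u}\le\sqrt{t/n}+1/h$. So for all unit $u$ and both values of $s$,

$$\Big|\sum_{i\le n}f_{s,u}(x_i)-n\,\mathbb E\langle x,u\rangle^2\Big|\le Cht.\tag{12}$$

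Subtracting the two versions of (12) shows that at most $Ct$ indices have $\langle\bar x_i,u\rangle^2>2h$. By (b), those in $G$ contribute at most $C\Delta_0$ to $\sum_G\langle x_i,u\rangle^2$. The indices outside $G$ contribute at most $24ht$ to $\sum_if_{2h,u}(x_i)$. Thus (12) with $s=2h$ implies (c), once $C_0$ is large enough. ∎

## 6. The algorithm

Let $\tilde X_i$ be the observed points, and let $\Delta$ be as in Proposition 9 with $r=d$. Start with weights $c_i=1$ and repeat:

1. Compute $S=\frac1n\sum_ic_i\tilde X_i\tilde X_i^\top$. If $S$ is singular, output it. Otherwise put $y_i=(2\kappa S)^{-1/2}\tilde X_i$.
2. Find $\tilde{\mathbb E}\in\mathcal P$ maximizing $\sum_ic_i\tau_i$ to within $\Delta$, where $\tau_i=\tilde{\mathbb E}w_i\langle y_i,v\rangle^2$.
3. If $\sum_ic_i\tau_i\le2\Delta$, output $S$. Otherwise replace each $c_i$ by $c_i(1-\tau_i/\tau_{\max})$, where $\tau_{\max}=\max\{\tau_i:c_i>0\}$.

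Each update zeroes a weight, so there are at most $n$ updates.

**Proof of Theorem 1.** The vectors $x_i=(\kappa\Sigma)^{-1/2}X_i$ satisfy (2) with $r=d$, and $\mathbb Exx^\top=I/\kappa$. Let $j$ be the smallest power of two with $j\ge\max\{2,1/(4\eta)\}$. By Proposition 6 we may take $D=12j$ and $\sqrt\Lambda=d^{1/8+\eta}$. In the certifiable case take $D=4$ and $\Lambda=1$.

Put $\rho=\kappa\Delta/n$. Choose the constant in $\alpha$ so that $200\rho\le\alpha\le1$. Work on the event of Proposition 9. Let $G_0$ be $G$ with the corrupted indices removed, so $\#G_0^c\le13t$. We claim that throughout the algorithm

$$\sum_{i\in G_0}(1-c_i)\le\sum_{i\notin G_0}(1-c_i).\tag{13}$$

This holds initially. Suppose it holds at the start of a round. Then the weights $c_i1_{G_0}(i)$ fall short of $1_G$ by at most $14t$ in total. Parts (b) and (c) give

$$(1-15\rho)\Sigma\preceq\frac1n\sum_{i\in G_0}c_iX_iX_i^\top\preceq(1+15\rho)\Sigma.\tag{14}$$

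In particular $S\succeq\Sigma/2$. So for $i\in G_0$ we have $y_i=Rx_i$, where $R=(2S)^{-1/2}\Sigma^{1/2}$ has norm at most $1$.

The polynomial $|v|^2-|R^\top v|^2$ is a sum of squares. Hence the functional $f\mapsto\tilde{\mathbb E}f(w,R^\top v)$ belongs to $\mathcal P$, and (a) gives $\sum_{G_0}c_i\tau_i\le\Delta$. If the algorithm does not stop, then $\sum_{G_0^c}c_i\tau_i>\Delta$. The update therefore removes more weight outside $G_0$ than inside, which preserves (13).

At termination the optimum in step 2 is at most $3\Delta$. Point evaluations give $\|\sum_{i\in I}c_iy_iy_i^\top\|\le3\Delta$ whenever $\#I\le t$. Splitting $G_0^c$ into 13 such sets,

$$\frac1n\sum_{i\notin G_0}c_i\tilde X_i\tilde X_i^\top\preceq78\rho\,S.$$

Together with (14) and $\rho\le1/200$, this gives

$$(1-15\rho)\Sigma\preceq S\preceq\frac{1+15\rho}{1-78\rho}\,\Sigma\preceq(1+200\rho)\Sigma.\qquad∎$$

**Remark (effective rank).** Suppose $\|\Sigma\|$ and $\operatorname{tr}\Sigma$ are known, as in [CHKRT]. The vector $x=X/\sqrt{\kappa\|\Sigma\|}$ satisfies (2) with $r=\operatorname{tr}\Sigma/\|\Sigma\|$. Run the algorithm with this $r$ and with $y_i=\tilde X_i/\sqrt{\kappa\|\Sigma\|}$, omitting the singularity test. The same proof, with $R=I$, gives $\|S-\Sigma\|\le54\kappa\|\Sigma\|\Delta/n$ for $\max\{2,r\}\le t\le n$. So in operator norm, $d$ may be replaced by the effective rank outside the logarithm.

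**Proof of Corollary 4.** We use robust gradient descent [PSBR] with Hopkins's mean estimator [Hop]. From $k\ge C\log(1/\delta)$ samples with unknown covariance $\Gamma$, that estimator runs in polynomial time and, with probability $1-\delta$, has error at most $C\sqrt{(\operatorname{tr}\Gamma+\|\Gamma\|\log(1/\delta))/k}$.

Apply Theorem 1 to half the sample of $(X,Y)$, with $t=d+1$ and $\eta=1/32$. Except with probability $2^{-d-1}$, it returns a $(1\pm0.1)$-approximation of the joint second-moment matrix. Let $S$ be its $X$-block, and put $e(\beta)=|S^{1/2}(\beta-\beta^*)|$. The plug-in least-squares solution has risk at most $\frac{11}{9}\sigma^2$, hence $e\le\sigma$. Start from this solution.

For $s=J,J-1,\dots,1$, where $J=\lceil\log_2n\rceil$, take $\lfloor n/(4s^2)\rfloor$ fresh samples. Estimate the mean of

$$W=S^{-1/2}X(Y-\langle\beta,X\rangle)$$

by $\hat W$, with $\delta=2^{-d-s-1}$. Replace $\beta$ by $\beta+S^{-1/2}\hat W$.

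Write $\Sigma_X=\mathbb EXX^\top$. Then $\mathbb EW=S^{-1/2}\Sigma_X(\beta^*-\beta)$ and $\|I-S^{-1/2}\Sigma_XS^{-1/2}\|\le1/9$. By (1), $\operatorname{Cov}W\preceq C\kappa^2(\sigma+e)^2I$. Therefore

$$e_{\rm new}\le e/9+C\kappa(\sigma+e)s^{3/2}\sqrt{d/n}\le e/4+C\kappa\sigma s^{3/2}\sqrt{d/n}.$$

The second inequality holds because $\kappa^2J^3d/n$ is small when $C_\kappa$ is large. Unrolling gives $e\le4^{-J}\sigma+C\kappa\sigma\sqrt{d/n}$. The failure probabilities sum to at most $2^{-d}$. ∎

## 7. The lower bound

The planted distribution has large kurtosis, so an estimator has no direct obligation to work on it. But a planted sample is a not-too-unlikely sample from a distribution of bounded kurtosis. A high-confidence estimator must therefore handle it.

**Proof of Theorem 2.** Suppose such an estimator exists. Set

$$a=\frac{2-\gamma}{3},\qquad b=2-2a-\eta,\qquad p=d^{-a},\qquad m=\lfloor d^b\rfloor,\qquad\pi=\frac m{2n}\le\frac12.$$

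Then $m\sim d^{-\eta}(dt)^{2/3}$ and $mp\le d^{-\eta}t$.

Given $m$ input vectors, generate $n$ points independently as follows. With probability $1-\pi$, draw a fresh $N(0,I)$ vector. Otherwise take the next input vector and multiply it by $\pi^{-1/4}$. The inputs run out with probability $o(1)$.

Let $P_0$ and $P_{u,q}$ be the laws of one generated point when the inputs have laws $N(0,I)$ and $\nu_{u,q}$. The covariances of $P_0$ and $P_{u,p^2}$ are

$$\Sigma_0=(1-\pi+\sqrt\pi)I,\qquad\Sigma_u=\Sigma_0-\tfrac{1-p}{2}\sqrt\pi\,uu^\top.$$

Both lie between $I/2$ and $2I$. For large $d$, $\|\Sigma_0-\Sigma_u\|\ge\sqrt\pi/4$.

Both laws are certifiable with $\kappa=6$. Indeed, $Z\sim\nu_{u,p^2}$ has covariance $\Gamma\preceq I$, and

$$\mathbb E\langle Z,v\rangle^4=3(v^\top\Gamma v)^2+\tfrac{1-3p^2}{4}\langle u,v\rangle^4.$$

So under either law, $7|v|^4-\mathbb E\langle X,v\rangle^4$ is a sum of squares. So is $36(v^\top\Sigma v)^2-7|v|^4$.

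The promised error is $o(\sqrt\pi)$. Thus under $P_0^{\otimes n}$ we have $\|\hat\Sigma-\Sigma_0\|<\sqrt\pi/8$ with probability $1-o(1)$. Under $P_{u,p^2}^{\otimes n}$, the event $\mathcal E_u=\{\|\hat\Sigma-\Sigma_u\|\ge\sqrt\pi/8\}$ has probability at most $2^{-t}$.

The planted input produces $P_{u,p}$. The laws $P_{u,p}$ and $P_{u,p^2}$ differ only in the probability that $s\ne0$. By data processing,

$$\mathrm{KL}\big(P_{u,p}^{\otimes n}\,\|\,P_{u,p^2}^{\otimes n}\big)\le n\pi\,\mathrm{KL}\big(\mathrm{Ber}(p)\,\|\,\mathrm{Ber}(p^2)\big)\le n\pi p\log(1/p)=o(t).$$

For any event $\mathcal E$, data processing also gives $Q(\mathcal E)\log(1/P(\mathcal E))\le\mathrm{KL}(Q\|P)+\log2$. This remains true when the estimator's independent randomness is included. Hence $P_{u,p}^{\otimes n}(\mathcal E_u)=o(1)$, uniformly in $u$.

The test that declares "planted" when $\|\hat\Sigma-\Sigma_0\|\ge\sqrt\pi/8$ therefore has vanishing error. This contradicts the hypothesis. ∎

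Finally, we record the unconditional evidence for the hypothesis. The calculation follows [MaW].

**Proposition 10.** Let $\mathbb E_0$ and $\mathbb E_1$ denote the null and planted expectations. Every polynomial $f$ of degree $\ell\le p^2d/16$ in the $m$ input vectors satisfies

$$(\mathbb E_1f-\mathbb E_0f)^2\le\Big(\exp\frac{128\,m\ell^2}{p^2d^2}-1\Big)\operatorname{Var}_0f.$$

In the regime of the hypothesis, the factor in parentheses is $o(1)$ for all degrees up to $d^c$, for some $c>0$.

*Proof.* Let $h_k$ be the orthonormal Hermite polynomials. The density of $\nu_{u,p}$ relative to $N(0,I)$ is $\sum_kc_kh_k(\langle u,\cdot\rangle)$, where $c_k=2^{-k/2}\,\mathbb Eh_k(s)$. Here $c_0=1$, while $c_2$ and all odd coefficients vanish.

We have $|h_k(0)|\le1$, and $|h_k(y)|\le(2|y|)^k$ for $|y|\ge1$. Thus $c_k^2\le4p^2(2/p)^k$ for $k\ge4$.

For independent uniform unit vectors $u,u'$ and even $k\le\ell$, we have $\mathbb E\langle u,u'\rangle^k\le(\ell/d)^{k/2}$. Put $\zeta=(2/p)\sqrt{\ell/d}\le1/2$. The projection of the likelihood ratio onto polynomials of degree at most $\ell$ has squared norm

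$$\sum_{k_1+\dots+k_m\le\ell}\mathbb E\langle u,u'\rangle^{\sum k_i}\prod_ic_{k_i}^2\le\Big(1+4p^2\sum_{k\ge4}\zeta^k\Big)^m\le\exp(8mp^2\zeta^4).$$

Subtract the constant term and apply Cauchy–Schwarz. ∎
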